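# Areas of minimal submanifolds determine the metric in every dimension and codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Σ be a nondegenerate minimal submanifold of dimension at least two, with boundary on ∂M. We prove that the areas of the minimal submanifolds near Σ determine the ambient metric on a full neighbourhood of Σ. The dimension, codimension and signature are arbitrary, and no analyticity, smallness or stability is assumed. For smooth metrics this proves the least-area rigidity conjecture of Alexakis, Balehowsky and Nachman, and its analogue in every dimension. The proof includes a solution of the Calderón problem for arbitrary systems of Laplace type.

## 1. Introduction

### 1.1. Results

All objects are smooth up to the boundary. Let $(M,g)$ be an $n$-manifold with boundary. The metric is Riemannian, or pseudo-Riemannian with $\partial M$ having a spacelike normal. Fix $2\le k\le n-1$.

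A compact connected embedded spacelike $k$-submanifold $\Sigma$ is *admissible* if:

- its mean curvature vanishes;
- it meets $\partial M$ transversally, exactly along $\partial\Sigma\neq\emptyset$;
- no nonzero Jacobi field vanishes on $\partial\Sigma$.

Every $\gamma\subset\partial M$ that is $C^\infty$-close to $\partial\Sigma$ then bounds a unique admissible $\Sigma(\gamma)$ close to $\Sigma$. Let $\mathcal A_\Sigma(\gamma)$ be its area. In the next three statements, $(M_1,g_1)$ and $(M_2,g_2)$ have the same boundary and induce the same metric on it.

**Theorem 1.** *Let $\Sigma_j\subset M_j$ be admissible, with $\partial\Sigma_1=\partial\Sigma_2$. Suppose that $\mathcal A_{\Sigma_1}=\mathcal A_{\Sigma_2}$ near this boundary. Then there is an isometry from a neighbourhood of $\Sigma_1$ onto a neighbourhood of $\Sigma_2$ that is the identity on $\partial M$ and maps $\Sigma_1$ onto $\Sigma_2$.*

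These data see only a neighbourhood of $\Sigma$, so the conclusion is optimal. It fails for $k=1$: rearranging the layers of a slab $dt^2+h(t)dx^2$ does not change the lengths of nearly vertical geodesics.

**Corollary 2.** *Let open sets $U_j\subset M_j$ be foliated by smooth families $\Sigma_j^t$ of admissible submanifolds. Suppose that each pair $\Sigma^t_1,\Sigma^t_2$ satisfies the hypotheses of Theorem 1. Then there is an isometry $U_1\to U_2$ that is the identity on $U_1\cap\partial M$.*

For Lorentzian $g$ and $k=n-2$, this is uniqueness for bulk metric reconstruction from extremal areas in holography, with the boundary at finite distance.

The *least area* of $\gamma$ is the infimum of the masses of integral currents with boundary $\gamma$.

**Theorem 3.** *Let $g_1,g_2$ be Riemannian metrics on the closed $n$-ball $M$, $n\ge3$. Suppose that $M$ minus two boundary points is foliated by a smooth family of $g_1$-minimal $(n-1)$-discs $\Sigma^t$, properly embedded and transverse to $\partial M$. Suppose that the least areas for $g_1$ and $g_2$ agree near each $\partial\Sigma^t$. Assume either that*

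*(a) $g_2$ has such a foliation with the same leaf boundaries, or*

*(b) $n\le7$ and $\partial M$ is strictly mean convex for $g_2$.*

*Then $g_1=\Psi^*g_2$ for a diffeomorphism $\Psi$ fixing $\partial M$.*

**Corollary 4.** *Let $\Omega\subset\mathbb R^{n-1}$ be a smooth bounded domain, $n\geq3$. Suppose that $\overline\Omega\times\{0\}$ is admissible for two metrics $c_j\,dx^2$ on $\overline\Omega\times\mathbb R$. If the Dirichlet-to-Neumann maps $u|_{\partial\Omega}\mapsto\partial_\nu u$ of the two minimal surface equations agree for small data, then $c_1/c_2$ is constant near $\overline\Omega\times\{0\}$.*

These results rest on a linear theorem. An operator on a real vector bundle of rank $m$ has *Laplace type* if locally
$$L=g^{ab}\partial_a\partial_b+B^a\partial_a+C,$$
where $(g^{ab})$ is an inverse Riemannian metric and $B^a,C$ are arbitrary $m\times m$ matrices.

**Theorem 5.** *Let $L_1,L_2$ have Laplace type and trivial Dirichlet kernel, on compact connected manifolds $\Sigma_1,\Sigma_2$ of dimension $k\ge2$ with nonempty boundary. Suppose that boundary collars, and the bundles over them, are identified so that:*

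- *the principal symbols are proportional at boundary points;*
- *solutions of $L_ju_j=0$ with equal boundary values have equal first derivatives on the boundary.*

*Then there are a conformal diffeomorphism $\phi:\Sigma_1\to\Sigma_2$ and a bundle isomorphism $J$ over $\phi$, both the identity on the boundary, such that $u_2(\phi(x))=J_xu_1(x)$ for all such pairs of solutions.*

### 1.2. Previous results

Nurminen [N] recovered the Taylor series of $c$ at $x_n=0$ in the setting of Corollary 4, assuming $\partial_{x_n}^2c=0$ there.

Alexakis, Balehowsky and Nachman [ABN] conjectured that a 3-ball foliated by area-minimizing surfaces is determined by the areas of the leaves and their perturbations. They proved this for nearly Euclidean metrics and for thin or straight ones. For $n=3$, Cârstea, Liimatainen and Tzou [CLT] recovered the two fundamental forms of a single minimal surface.

The strongest previous result is that of Cârstea, Lassas, Liimatainen and Tzou [CLLT]. They prove Corollary 2 for Riemannian 3-manifolds in an exterior formulation: the metrics agree on an exterior collar, and the data are the functions $\mathcal A_\Sigma$ rather than least areas.

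For hypersurfaces in higher dimensions, Busch, Liimatainen, Salo and Tzou [BLST] recover a conformal factor close to 1 on an analytic background. Bao, Cao, Fischetti and Keeler [BCFK] gave a physical argument for Corollary 2 when $k=2$. See also [ALLS, Ch, GSUZ]. To my knowledge, Theorem 1 is new for every pair $(k,n)$.

Several cases of Theorem 5 are known. For $k=2$, [CLT] treats scalar Schrödinger operators, and [AGTU] treats systems on a known surface. For $k\ge3$, recent preprints of OpenAI treat the Laplace–Beltrami operator [O1] and unitary connections on a trivial rank-two bundle without potential [O2], even with partial data. Scalar potentials on a known manifold are treated in [CJLT]. These results do not cover general Jacobi operators.

### 1.3. Method and credit

The proof of Theorem 5 follows the strategy of [O1, O2]. One continues a mixed Green kernel to shrinking spheres, bounds the resulting transfer density by comparing raising and lowering operators, and closes a superlinear bootstrap. The trace normalization and the conformal Killing equation for the first moment come from [O2]. The matching of points follows [LLS, O1]. We give a complete proof and use no theorem from these preprints.

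Theorem 5 identifies each minimal submanifold conformally. In Section 6 we show that these identifications come from a single ambient map, by an argument in the spirit of Bäcklund's theorem on contact transformations. No higher-order linearization is needed.

We use standard elliptic theory and pseudodifferential calculus. In particular, a Dirichlet-to-Neumann map is a classical pseudodifferential operator that depends smoothly on parameters, with symbol given by the usual factorization [LU].

## 2. Continuation in two variables

Call $\varphi$ a *weight* for $g$ if $d\varphi\ne0$ and
$$\nabla^2\varphi(\mathbf n,\mathbf n)+\nabla^2\varphi(e,e)>0\qquad\text{for }\mathbf n=\nabla\varphi/|\nabla\varphi|\text{ and all unit }e\perp \mathbf n .$$
This condition is open and conformally invariant. Hörmander's Carleman estimate [H, Ch. VIII] states that, for $u$ supported in a fixed compact set and for large $s$,
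$$s^{3/2}\|e^{s\varphi}u\|+s^{1/2}\|e^{s\varphi}\nabla u\|\le C\|e^{s\varphi}Lu\|.$$
Lower-order terms are absorbed, so it holds for all $L$ of Laplace type. It gives unique continuation from open sets and from Cauchy data.

Given two operators of Laplace type, a *product solution* is an $\mathbb R^m\otimes\mathbb R^m$-valued function $F(x,y)$ that solves the first equation in $x$ and the second in $y$. Each operator acts on its own tensor factor. Their sum has Laplace type, so product solutions have unique continuation.

The next lemma is a version of the cross theorem of Siciak and Zaharjuta.

**Lemma 2.1.** *For $j=1,2$, let $U_j\subset D_j$ and $V_j\Subset D_j$ be bounded open sets. Let $\varphi_j$ be a weight near $\overline V_j$, with $\varphi_j<1$ on $\overline V_j$ and $\varphi_j<0$ on $\partial V_j\setminus U_j$. Let $F$ be an $L^2$ product solution on the cross $(U_1\times D_2)\cup(D_1\times U_2)$. Then there is a product solution on*
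$$\mathcal Z=\{(x,y)\in V_1\times V_2:\ \varphi_1(x)+\varphi_2(y)>1\}$$
*that equals $F$ where $\mathcal Z$ meets the cross. It is locally bounded by $C\|F\|$, uniformly under small smooth perturbations of the operators.*

*Proof.* Given a point of $\mathcal Z$, choose $\omega_j\in(0,1)$ with $\omega_1+\omega_2<1$, and balls $O_j\Subset V_j\cap\{\varphi_j>1-\omega_j\}$ about its two components. Apply the Carleman estimate to a solution $u$ cut off near $\partial V_j$. This gives
$$e^{s(1-\omega_j)}\|u\|_{O_j}\le C(e^s\|u\|_{U_j}+\|u\|_{D_j}).$$
Optimizing in $s$,
$$\|u\|_{O_j}\le C\|u\|_{U_j}^{1-\omega_j}\|u\|_{D_j}^{\omega_j}.\tag{2.1}$$

Let $R$ be the restriction map from the Hilbert space of $L^2$ solutions on $D_1$ to $L^2(U_1)$. For $i\geq 0$, let $\Pi_i$ be the spectral projection of $R^*R$ for $(e^{-2i-2},e^{-2i}]$. Define product solutions on $D_1\times D_2$ by
$$F_i(\cdot,y)=(R^*R)^{-1}\Pi_iR^*\big(F(\cdot,y)|_{U_1}\big).$$
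For $y\in U_2$ this equals $\Pi_iF(\cdot,y)$. Hence the norms of $F_i$ on
$$D_1\times D_2,\quad U_1\times D_2,\quad D_1\times U_2,\quad U_1\times U_2$$
are at most $\|F\|$ times $e^{i+1},1,1,e^{-i}$ respectively. Applying (2.1) in each variable and Hölder's inequality,
$$\|F_i\|_{O_1\times O_2}\le Ce^{i(\omega_1+\omega_2-1)}\|F\|.$$
So $\sum F_i$ converges locally on $\mathcal Z$.

By orthogonality, the series also converges on each arm of the cross, and it converges to $F$ on $U_1\times U_2$. By (2.1), its sum equals $F$ on $O_1\times U_2$ and on $U_1\times O_2$. ∎

**Lemma 2.2.** *Let $\Omega$ be an open set with smooth boundary near $(x_0,y_0)\in\partial\Omega$. Suppose there are weights $\varphi,\varphi'$, vanishing at $x_0,y_0$ respectively, such that locally $\{\varphi(x)+\varphi'(y)>0\}\subset\Omega$. Then every product solution on $\Omega$ extends across $(x_0,y_0)$.*

*Proof.* Take $x_0=0$. For small $c,\varrho>0$, the function $\tilde\varphi=\varphi-c|x|^2$ is a weight on $|x|\le2\varrho$, and $\tilde\varphi\le\varphi-c'\varphi^2$ for some $c'>0$. For small $a>0$ define, inside $|x|<2\varrho$,
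$$U_1=\{\varphi>a+a^3\},\qquad D_1=\{\varphi>-a\},$$
$$V_1=\{|x|<\varrho,\ -a+a^3<\varphi<a+2a^3\}.$$
The weight $\varphi_1=(\tilde\varphi+a+c'a^2/2)/(2a)$ satisfies the hypotheses of Lemma 2.1, and $\varphi_1(x_0)>1/2$. Do the same in $y$, with the same $a$.

The cross is relatively compact in $\Omega$, and $(x_0,y_0)\in\mathcal Z$. Keeping $x=x_0$, move $y$ from $y_0$ along the gradient line of $\varphi'$ until it enters $U_2$. Apart from its initial point, this path lies in $\mathcal Z\cap\Omega$, and it ends in the cross. By unique continuation, the new solution agrees with the old one on $\Omega$ near $(x_0,y_0)$. ∎

## 3. An estimate for spherical harmonics

Let $S=S^{k-1}$, with Sobolev norms $\|\cdot\|_s$. Identify spherical harmonics of degree $\ell$ with harmonic polynomials in $z\in\mathbb R^k$. We also write $\ell$ for the degree operator, which is the Dirichlet-to-Neumann map of the unit ball. Put
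$$\nu=\tfrac{k-2}2,\qquad\mu=\ell+\nu,\qquad A_a=\partial_{z_a},\qquad M_{ab}=z_a\partial_{z_b}-z_b\partial_{z_a}.$$
The operators $\ell,A_a,M_{ab}$ are pseudodifferential of order one on $S$. Repeated indices are summed.

For $p$ of degree $\ell$, the $L^2(S)$ adjoint $A_a^*p$ is $2\mu+2$ times the degree $\ell+1$ component of $z_ap$. For $\ell\ge1$ this reads
$$A_a^*p=(2\mu+2)\big(z_ap-|z|^2\partial_ap/(2\mu)\big).$$
Direct differentiation gives, on degree $\ell\geq1$,
$$A_bA_a^*=(2\mu+2)(\delta_{ab}+M_{ab})+(1-\mu^{-2})A_b^*A_a,\tag{3.1}$$
$$A_a^*M_{ab}=-\ell A_b^*,\qquad A_aM_{ab}=(\ell+2\nu)A_b.\tag{3.2}$$
On degree $\ell-1$ we have $\sum_a\|A_a^*q\|^2\le4\mu^2\|q\|^2$. By duality, for $p_a$ of degree $\ell$,
$$\|A_ap_a\|^2\le4\mu^2\textstyle\sum_a\|p_a\|^2.\tag{3.3}$$

Let $e_a$ be vector fields on a ball in $\mathbb R^k$, with $e_a=\partial_{x_a}+O(\lambda)$ in $C^1$. Let $\sigma(x)$ and $\tau(x)\geq1$ satisfy
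$$\partial^2\sigma\ge\tfrac12\tau I,\qquad|d\sigma|\le2\tau.\tag{3.4}$$
Write $\sigma_a=e_a\sigma$, and let $\Pi$ be the projection that removes the mean over $S$. Define
$$X=A_a^*\Pi(e_a-\sigma_a\ell),\qquad Y=-\Pi A_a(e_a+\sigma_a\ell).$$
On degrees $\ell\geq1$ define also
$$Z_a=e_a+s_bM_{ab}-\nu s_a,\qquad s_a=\frac\ell\mu\sigma_a .$$
The following is a form of the Pestov identity localized in frequency; compare [PSU].

**Lemma 3.1.** *For small $\lambda$, and smooth compactly supported $\rho(x,\theta)$ with mean zero on $S$,*
$$\|X\rho\|^2-\|Y\rho\|^2\ge c\,\mathcal N(\rho)^2,\qquad \mathcal N(\rho)^2:=\int\big(\|Z\rho\|_{1/2}^2+\tau\|\rho\|_{3/2}^2\big)\,dx .$$
*The constant $c>0$ and the threshold for $\lambda$ do not depend on $\sigma$ or $\tau$.*

*Proof.* The operator $X$ raises the degree by one and $Y$ lowers it by one. So we may assume that $\rho$ has a single degree $\ell\ge1$. By (3.2), $X\rho=A_a^*Z_a\rho$ and $Y\rho=-\Pi A_aZ_a\rho$. By (3.1),
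$$\|X\rho\|^2=(2\mu+2)\big(\|Z\rho\|^2+\mathcal I\big)+(1-\mu^{-2})\|A_aZ_a\rho\|^2,\qquad \mathcal I=\langle M_{ab}Z_a\rho,Z_b\rho\rangle .$$
If $\ell=1$, then $Y\rho=0$ and $\mu\ge1$. If $\ell\ge2$, then $\mu\ge2$ and we use (3.3). In both cases
$$\|X\rho\|^2-\|Y\rho\|^2\ge(2\mu+2)\big(\tfrac13\|Z\rho\|^2+\mathcal I\big).\tag{3.5}$$

The commutation relations of the $M_{ab}$ give $[Z_b,M_{ab}]=-2\nu s_bM_{ab}$. Also $Z_b^*=-Z_b-2\nu s_b+O(\lambda)$. Hence $Z_b^*M_{ab}=-M_{ab}Z_b+O(\lambda\ell)$, and
$$\mathcal I=\tfrac12\langle M_{ab}[Z_a,Z_b]\rho,\rho\rangle+O(\lambda\ell\|Z\rho\|\|\rho\|).$$
With $N_a=s_cM_{ac}$,
$$[Z_a,Z_b]=(e_as_c)M_{bc}-(e_bs_c)M_{ac}+s_bN_a-s_aN_b-|s|^2M_{ab}+O(\lambda)Z+O(\lambda\tau\ell).$$
Up to an error $O(\lambda)\int(|Z\rho|^2+\tau\ell^2|\rho|^2)$, we obtain
$$\mathcal I=\int(e_as_c)\langle M_{bc}\rho,M_{ba}\rho\rangle+\int\Big(\tfrac12|s|^2\sum_{a,b}|M_{ab}\rho|^2-\sum_a|N_a\rho|^2\Big).$$
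The second integrand is nonnegative, as one sees by rotating $s$ onto a coordinate axis. The first integral is at least $c\int\tau\ell^2|\rho|^2$, by (3.4) and the identity $\sum\|M_{ab}p\|^2=2\ell(\ell+2\nu)\|p\|^2$. Insert this in (3.5). ∎

## 4. Local continuation of the operator

Let $L_j=g_j^{ab}\partial_a\partial_b+B_j^a\partial_a$ be defined near $0\in\mathbb R^k$, with $g_j(0)=I$ and with $L_1=L_2$ on $\{z_k<0\}$. A *pair* consists of solutions of $L_ju_j=0$ that agree on $\{z_k<0\}$.

**Proposition 4.1.** *Assume the following near $0$.*

1. *There are pseudodifferential operators $G_j$ with $L_jG_j=G_jL_j=I$ on test functions, whose kernels agree on $\{z_k<0\}^2$.*
2. *There are $m\times m$ matrix pairs $(\Xi_1^a,\Xi_2^a)$ with $\Xi_1^a=z_aI+O(|z|^2)$ and $\operatorname{tr}\Xi_1^a=\operatorname{tr}\Xi_2^a$.*
3. *For each $\mathbb R^m$-valued harmonic quadratic form $Q$, there is a pair with $u_1=Q+O(|z|^3)$.*

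*Then $L_1$ is a positive scalar multiple of $L_2$ near $0$.*

The proof occupies the rest of this section.

### Step 1. Dilation and the mixed kernel

Replace $z$ by $\lambda z$ and multiply $L_j$ by $\lambda^2$. As $\lambda\to0$, both operators tend to $\Delta$ on compact sets, and their difference is $O(\lambda^\infty)$ in $C^\infty$. On compact sets off the diagonal, the rescaled kernels are $O(\lambda^{-C})$.

Divide the dilated $\Xi^a_j$ by $\lambda$, and a basis of the pairs in (3) by $\lambda^2$. Linear combinations of the resulting columns are called *test pairs*. They converge to harmonic polynomials of degree at most two, and satisfy $u_2-u_1=O(\lambda^\infty)$.

For $x\ne y$, define $H(x,y)=G_1(x,y)$ if $x_k<0$, and $H(x,y)=G_2(x,y)$ if $y_k<0$. This is a product solution for $L_2$ in $x$ and the transpose $L_1^t$ in $y$.

**Claim.** *Given a compact set off the diagonal, for small $\lambda$ the kernel $H$ extends to a neighbourhood of it, with bounds $O(\lambda^{-C})$.*

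Take $x\ne y$ with $x_k,y_k\ge0$. Translate both points downwards at equal speed, until just after one of them enters $\{z_k<0\}$. We continue $H$ backwards along this path.

After a horizontal rigid motion, we are in one of three cases:

- $x_1<0<y_1$;
- $y$ lies directly below $x$, and $x_1>0$;
- $x$ lies directly below $y$, and $x_1<0$.

Let $\vartheta\in(-\pi/2,3\pi/2)$ be the polar angle in the $(z_1,z_k)$-plane. In each case, $\vartheta(x)-\vartheta(y)$ has a positive lower bound along the path.

Off the axis $z_1=z_k=0$, the Euclidean metric is conformal to $d\vartheta^2+g_{\mathbb H}$, where $g_{\mathbb H}$ is the metric of hyperbolic $(k-1)$-space (a line if $k=2$). Choose a proper function $q\ge0$ on that space with $|dq|,|\nabla^2q|\le\frac12$. For small $\eta>0$,
$$\varphi_1=\pi^{-1}\big(\vartheta+\eta(\vartheta^2-q)\big)-10\eta$$
is a weight. Put
$$\begin{aligned}D_1&=\{-\eta<\vartheta<\pi+4\eta,\ q<20/\eta\},\\ U_1&=D_1\cap\{\vartheta>\pi+2\eta\},\\ V_1&=\{0<\vartheta<\pi+3\eta,\ q<10/\eta\}.\end{aligned}$$
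Define $\varphi_2,D_2,U_2,V_2$ by replacing $\vartheta$ with $\pi-\vartheta$. The cross is relatively compact in the original domain of $H$. For fixed $\eta$ and small $\lambda$, Lemma 2.1 applies.

Along the path,
$$\varphi_1(x)+\varphi_2(y)=1+(\vartheta(x)-\vartheta(y))/\pi+O(\eta),$$
so the path lies in $\mathcal Z$ when $\eta$ is small. At its end, rotate the lower point about the axis into its set $U_j$. This motion stays in $\mathcal Z$ and in the original domain of $H$. So the solution on $\mathcal Z$ does continue $H$ along the path.

Continuation along a path is unique, and the same $\mathcal Z$ serves for all nearby paths. The continuations therefore define a single-valued product solution. Compactness proves the claim.

### Step 2. The radii

Make the conformal change of variable
$$z=\mathfrak m(x)=\frac{x-|x|^2\mathbf e_k/2}{|\mathbf e_k-x/2|^2},\qquad x\in\mathbb B_{3/2},$$
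where $\mathbb B_\varrho=\{|x|<\varrho\}$ and $\mathbf e_k$ is the last basis vector. The half-space $z_k\ge0$ becomes $K=\{x_k\ge|x|^2/2\}$.

Multiply the operators by positive functions so that $g_j^{11}=1$. Multiply $H$ and $G_1$ by the positive function of $y$ that keeps $G_1$ inverse to $L_1$. Now $g_j=I+O(\lambda)$, and all coefficients are smooth in $(x,\lambda)$ up to $\lambda=0$. The difference $L'=L_2-L_1$ is $O(\lambda^\infty)$ and vanishes off $K$.

Let $\psi=x_k-|x|^2/4-1/32$. Then $\psi<1$, $\psi(0)<0$, and $\psi\ge1/32$ on $K\setminus\mathbb B_{1/2}$. For $0<\delta\le1$, define $w\in(0,1)$ and $r,\sigma,\tau$ by
$$w+\delta\log w=\psi,\qquad r=\varepsilon w^N,\qquad\sigma=-\log r,\qquad\tau=\frac N{w+\delta}\ge\frac N2 .$$
As a function of $\psi$, $\log w$ is concave with derivative $1/(w+\delta)$. So (3.4) holds, and $|\partial^\alpha\sigma|\le C_\alpha\tau^{|\alpha|}$ for $|\alpha|\geq1$. Moreover:

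- $r$ decreases as $\delta$ decreases, and $r\to0$ on $\{\psi<0\}$ as $\delta\to0$.
- With $\varepsilon_1=100^{-N}\varepsilon$, we have $r\ge\varepsilon_1$ everywhere if $\delta=1$, and on $\{\psi>1/100\}$ for every $\delta$.

Fix $C_0=C_0(k)$ larger than every exponent of $\tau$ that occurs below. We choose $N\ge100C_0$ large, then $\varepsilon$ small, then $\lambda$ small, all independently of $\delta$. Since $\tau\le N/w$, we can arrange that
$$\tau^{C_0}\le r^{-1/100}.\tag{4.1}$$
Implicit constants below are independent of $N,\varepsilon,\lambda,\delta$. The exceptions are those in $O(\lambda^\infty)$ and $O(\lambda^{-C})$, which may depend on $N$ and $\varepsilon$. By Step 1 we may assume that $H$ is defined for $|x-y|\ge\varepsilon_1/10$.

Let $d_\delta$ be the distance of the metric $\hat g=r^{-2}g_1$, and put
$$\Omega_\delta=\{(x,y):x\in\mathbb B_1,\ |x-y|<1/10,\ d_\delta(x,y)>1/2\}.$$
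Since $r\tau$ is small, $\hat g$ is close to a Euclidean metric on balls of $\hat g$-radius 2. In particular, $d_\delta$ is smooth there off the diagonal, and the fibres of $\Omega_\delta$ over $x$ are connected shells.

Consider two statements.

**(a$_\delta$)** On $\mathbb B_1$, the coefficients of $L'$ and their derivatives up to order four are bounded by $r^{3/2}$.

**(b$_\delta$)** There is a product solution on $\Omega_\delta$ that equals $H$ for $|x-y|>1/20$.

Both hold for $\delta=1$. The solution in (b$_\delta$) is unique, and we again call it $H$. By unique continuation in $y$, it equals $G_1$ for $x\notin K$, and it equals the extension from Step 1 where $\psi(x)>1/100$.

In Steps 3–5 we assume (a$_\delta$) and (b$_\delta$), and prove both for slightly smaller $\delta$.

### Step 3. Shrinking the tube

The sectional curvature of $\hat g$ on a plane $\mathcal P$ is
$$r^2\big(K_{g_1}(\mathcal P)-\operatorname{tr}_{\mathcal P}\nabla^2\sigma-|d\sigma|^2+|d\sigma|_{\mathcal P}|^2\big)\le-r^2\tau/2 .$$
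Let $d_\delta(x_0,y_0)=1/2$ with $x_0\in\mathbb B_1$, and use $\hat g$-normal coordinates $\xi,\xi'$ at these points. The second variation formula for length gives
$$d_\delta\ge\tfrac12+\mathbf n\cdot\xi+\mathbf n'\cdot\xi'+2\kappa(|\xi_\perp|^2+|\xi'_\perp|^2)+o(|\xi|^2+|\xi'|^2).$$
Here $\kappa=c\,r(x_0)^2\tau(x_0)$, and $\mathbf n,\mathbf n'$ are the outward unit tangents of the connecting geodesic. Put
$$\varphi=\mathbf n\cdot\xi+\kappa\big(|\xi_\perp|^2-\tfrac12(\mathbf n\cdot\xi)^2\big),$$
and define $\varphi'$ in the same way. Both are weights for $g_1$, and locally $\varphi+\varphi'\le d_\delta-\frac12$.

By (a$_\delta$), the metrics $r^{-2}g_1$ and $r^{-2}g_2$ differ at $x_0$ by $O(r^{3/2})$ in $\hat g$-norm. Their connections differ by $O(r^{5/2}\tau)=O(r^{1/2}\kappa)$. So $\varphi$ is also a weight for $g_2$, and Lemma 2.2 extends $H$ across $(x_0,y_0)$.

By unique continuation, these local extensions agree in a collar of the hypersurface $d_\delta=1/2$. Compactness then gives the extension for slightly smaller $\delta$ over $\overline{\mathbb B}_{3/4}$. Over $\mathbb B_1\setminus K$ and over $\{\psi>1/100\}$, the extension exists for every $\delta$. These three sets cover $\mathbb B_1$, so (b) persists.

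### Step 4. A uniform bound for the transfer density

Write $O_j$ for an $x$-dependent classical pseudodifferential operator of order $j$ on $S$, whose $x$-derivatives $\partial^\alpha$ are $O(\tau^{|\alpha|})$ in each seminorm. At most four derivatives of $L'$ will be needed. We write $\partial$ for an $x$-derivative.

Let $E(x)=(g_1^{ab}(x))^{1/2}$ and $e_a=E_{ia}\partial_i$. Consider the ellipsoid
$$\mathcal E_x=\{x+r(x)E(x)z:|z|\le1\}.$$
Its boundary lies in the fibre of $\Omega_\delta$. If $L_1u=0$ near $\mathcal E_x$, set
$$Tu(x)=\int H(x,y)\,L_1(\chi u)(y)\,dy,$$
where $\chi$ is a cutoff equal to 1 near $\mathcal E_x$. This does not depend on $\chi$. We have $L_2Tu=0$, and $Tu=u$ off $K$. By unique continuation, $Tu_1=u_2$ on $\mathbb B_1$ for every test pair, and $T$ preserves constants.

Put $U(x,z)=u(x+rEz)$. As a function of $z$, it solves an equation whose coefficients are smooth in $(z,x,r,\lambda)$. This equation is $\Delta U=0$ when $r=0$, and has leading part $\Delta$ when $\lambda=0$. Its Dirichlet-to-Neumann map on the unit ball, taken with the radial derivative, therefore has scalar principal symbol and the form
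$$\Lambda=\ell+r(\lambda O_1+O_0).$$

Green's formula writes $Tu(x)$ in terms of $U|_S$ and $\Lambda U|_S$. Transposing $\Lambda$ and subtracting the Poisson kernel at the centre, we get
$$Tu(x)-u(x)=\int_S\rho(x,\theta)U(x,\theta)\,d\theta=:\langle\rho,U\rangle,\tag{4.2}$$
where $\rho$ is a smooth matrix function. It has mean zero on $S$ and vanishes for $x\notin K$. On $K\setminus\mathbb B_{1/2}$ it is $O(\lambda^{-C})$ with all derivatives, by Step 1.

**The equation for $\rho$.** The chain rule gives
$$\partial_iU=\big(r^{-1}E^{-1}\mathbf e_i-(\partial_i\sigma)z+E^{-1}(\partial_iE)z\big)\cdot\nabla_zU .$$
On $S$ we have $\partial_{z_a}U=A_aU+\theta_a(\Lambda-\ell)U$. Hence $\partial_i\langle\rho,U\rangle=\langle\nabla_i\rho,U\rangle$, where
$$\nabla_i=\partial_i+r^{-1}\alpha_i-(\partial_i\sigma)\ell+\lambda O_1+O_0+r\tau O_1,\qquad\alpha_i=(E^{-1})_{ai}A_a^* .$$

Put $P=\frac r2(g_2^{ij}\nabla_i\nabla_j+B_2^i\nabla_i)$. Applying $L_2$ to (4.2) gives $\langle P\rho,U\rangle=-\frac r2L'u(x)$. By (a$_\delta$) and interior estimates, this is $O(r^{1/2})\|U\|_{L^2(S)}$. The traces $U|_S$ are dense in $L^2(S)$, as one sees by solving the Dirichlet problem on slightly larger ellipsoids. Thus
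$$\|P\rho(x,\cdot)\|_0\lesssim1.\tag{4.3}$$

We now expand $P$. The most singular term cancels, because $g_1^{ij}\alpha_i\alpha_j=A_a^*A_a^*=0$. For the terms linear in $r^{-1}\alpha_i$, use
$$\partial_ir^{-1}=r^{-1}\partial_i\sigma,\qquad \ell\alpha_i=\alpha_i(\ell+1),\qquad g_1^{ij}\alpha_i\partial_j=A_a^*e_a .$$
Together with (a$_\delta$), this gives, on functions of mean zero,
$$P=X+R_1+R_2+O_1,$$
$$R_1=\lambda O_2,\qquad R_2=\tfrac r2g_2^{ij}\partial_i\partial_j+r^{1/2}\tau^2(O_1\partial+O_2).$$
The coefficients of $R_1$ and $R_2$ have scalar principal symbols.

**Coercivity.** Let $R=R_1+R_2$, and let $v$ have compact support in $\mathbb B_1$ and mean zero on $S$. Then
$$\begin{aligned}\|(X+R)v\|^2-\|(Y+R^*)v\|^2={}&\|Xv\|^2-\|Yv\|^2+2\operatorname{Re}\langle[R^*,X]v,v\rangle\\&+\langle[R^*,R]v,v\rangle+2\operatorname{Re}\langle R(X^*-Y)v,v\rangle .\end{aligned}$$
The definitions show that
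$$X^*-Y=\tau O_1,\qquad \|\partial v\|_{1/2}\lesssim\|Zv\|_{1/2}+\tau\|v\|_{3/2}.$$
We estimate the last three terms of the identity. Commutators lose one order because the principal symbols are scalar.

- The terms that do not involve $R_2$ are the quadratic form of an operator $\lambda(O_2\partial+\tau O_3)$. They are $O(\lambda)\mathcal N(v)^2$.
- The terms that involve $R_2$ are the quadratic form of an operator $r^{1/2}\tau^C(O_1\partial^2+O_2\partial+O_3)$, with $C$ absolute. No third $x$-derivative occurs. Indeed, the coefficients of $\partial^2$ in $R$ are scalar functions of $x$, and $[R^*,R]=[R^*-R,R]$ with $R^*-R$ of first order in $x$. After one integration by parts, (4.1) bounds these terms by $O(\varepsilon^{1/4})\mathcal N(v)^2$.

Finally, $\|O_1v\|^2\lesssim N^{-1}\mathcal N(v)^2$. Lemma 3.1 and our choice of constants now give
$$\mathcal N(v)\lesssim\|Pv\| .$$

Apply this to $v=\chi_0\rho$, where $\chi_0\in C_c^\infty(\mathbb B_1)$ equals 1 on $\mathbb B_{3/4}$. By (4.3) and the bounds for $\rho$ outside $\mathbb B_{1/2}$,
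$$\|\rho\|_{L^2(\mathbb B_{3/4}\times S)}=O(\lambda^{-C}),\quad\text{uniformly in }\delta .\tag{4.4}$$

### Step 5. Improving (a$_\delta$)

We use the following interpolation fact. Let $v$ vanish off $K$ and be $O(\lambda^\infty)$ in $C^\infty$, and let $1\le a\le2$. Then
$$\|r^{-a}v\|_{L^2(\mathbb B_{3/4})}=O(\lambda^{-C})\ \Longrightarrow\ |\partial^\alpha v|\le O(\lambda^\infty)\,r^{a-0.1}\ \text{ on }\mathbb B_1,\ |\alpha|\le6.\tag{4.5}$$
Outside $\mathbb B_{1/2}$ this is clear, since $r\ge\varepsilon_1$ on the support of $v$ there. For $x\in\mathbb B_{1/2}$, work on the ball $B$ of radius $1/\tau(x)$ about $x$, where $r$ is comparable to $r(x)$. For a large fixed $p$, Sobolev interpolation gives
$$|\partial^\alpha v(x)|\lesssim\tau^{6+k/2}\|v\|_{L^2(B)}^{0.99}\|v\|_{C^p}^{0.01}.$$
Now (4.5) follows from (4.1).

We have $\partial_a\Xi_1^c=(\partial_a\mathfrak m_c)I+O(\lambda)$. So there are unique matrices $D^a(x)$ with
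$$\Xi_2^c-\Xi_1^c=D^a\partial_a\Xi_1^c .$$
For a test pair, put $V=u_2-u_1-D^a\partial_au_1$. Both $D$ and $V$ vanish off $K$ and are $O(\lambda^\infty)$.

Insert Taylor's formula for $u_1$ in (4.2). Since $\rho$ has mean zero,
$$u_2-u_1=\Big(r\int_S\rho\,(E\theta)_a\,d\theta\Big)\partial_au_1+O(r^2\|\rho\|_0).$$
Applying this first to the $\Xi^c$ and then to a general test pair gives $|D|\lesssim r\|\rho\|_0$ and $|V|\lesssim r^2\|\rho\|_0$. By (4.4) and (4.5), with six derivatives,
$$D=O(\lambda^\infty)r^{0.9},\qquad V=O(\lambda^\infty)r^{1.9}.\tag{4.6}$$

At each point, consider the map that sends a test pair to the first and second derivatives of $u_j$, omitting $\partial_1^2u_j$. For $j=1,2$ it is an isomorphism with uniformly bounded smooth inverse, because this holds at $\lambda=0$. So at a given $x$ we may choose $\partial u_1=0$ and let $\partial^2u_1$ be any $g_1$-trace-free tensor. The equation $L_2(u_1+D^c\partial_cu_1+V)=0$ then gives
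$$\big((g_2^{bc}-g_1^{bc})I+2g_1^{ab}\partial_aD^c\big)Q_{bc}=O\big((|D|+r^{1.9})|Q|\big)\tag{4.7}$$
for all symmetric $g_1$-trace-free $Q$. Here we replaced $g_2^{ab}\partial_aD^c$ by $g_1^{ab}\partial_aD^c$, using (a$_\delta$) and (4.6).

Let $\mathring D^a$ be the traceless parts of the matrices $D^a$, with components now taken in the frame $e_a$. Hypothesis (2) gives $|\operatorname{tr}D|\lesssim\lambda|D|$, so $|D|\lesssim|\mathring D|$. Taking the traceless matrix part of (4.7) removes the metric term. Therefore the trace-free symmetric part of $e_a\mathring D^b$, in the indices $a,b$, is $O(|\mathring D|+r^{1.9})$.

Apply Lemma 3.1, with $1.9\sigma,1.9\tau$ in place of $\sigma,\tau$, to the degree-one function $v=r^{-1.9}\chi_0\mathring D^b\theta_b$. We have
$$Xv=(k+2)\,r^{-1.9}(\theta_a\theta_b-\delta_{ab}/k)\,e_a(\chi_0\mathring D^b).$$
Hence $\sqrt N\|v\|\lesssim\|Xv\|\lesssim\|v\|+1+O(\lambda^\infty)$. As $N$ is large, $\|v\|$ is bounded. By (4.5), $D=O(\lambda^\infty)r^{1.8}$ with six derivatives. By (4.6), the same holds for $u_2-u_1$.

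Now $L'u_2=-L_1(u_2-u_1)$, and $L'$ has no $\partial_1^2$ term and no term of order zero. The isomorphism above shows that the coefficients of $L'$ are $O(\lambda^\infty)r^{1.8}$ with four derivatives. For small $\lambda$ this is at most $\frac12r^{3/2}$, uniformly in $\delta$. So (a) persists for slightly smaller $\delta$.

### Step 6. Conclusion

Suppose both statements hold for all $\delta>\delta_*>0$. Then they hold at $\delta_*$, by continuity and because $\Omega_{\delta_*}$ is the increasing union of the $\Omega_\delta$. By Steps 3–5, they therefore hold for all $\delta\in(0,1]$. Letting $\delta\to0$ in (a$_\delta$) gives $L'=0$ on $\mathbb B_1\cap\{\psi<0\}$, which is a neighbourhood of $0$. This proves Proposition 4.1. ∎

## 5. Proof of Theorem 5

**Lemma 5.1.** *Let $L$ be as in Theorem 5. At finitely many distinct points, the 2-jets of solutions can be prescribed independently, subject only to $Lu=0$ at those points.*

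*Proof.* Extending $L$ to a thin exterior collar keeps the Dirichlet kernel trivial, so we may assume that the points are interior. Let $T$ be a distribution of order at most two, supported at the points, that annihilates all solutions. Solve $L^tw=T$ with zero boundary values.

By Green's formula, $w$ has zero Cauchy data. Since $k\ge2$, unique continuation shows that $w$ is supported at the points. The operator $L^t$ raises the order of such a distribution by exactly two, so $w$ has order zero. Thus $T(u)$ is a combination of the values of $Lu$ at the points. ∎

**Boundary jets.** Rescale $L_2$ so that the two metrics agree at boundary points. On each manifold choose a boundary defining function $t$ with
$$|dt|=1\ \text{ on the boundary},\qquad \operatorname{div}(|dt|^{k-2}\nabla t)=O(t^\infty).$$
This noncharacteristic Cauchy problem can be solved in Taylor series. In its own boundary normal coordinates, the conformal metric $|dt|^2g$ is $dt^2+h_t$, with $\partial_t\det h_t=O(t^\infty)$.

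Multiply by a positive function, and trivialize the bundle along the normal lines so as to remove the $\partial_t$ term. Each operator becomes
$$\partial_t^2+Q,\qquad Q=h^{\alpha\beta}\partial_\alpha\partial_\beta+B^\alpha\partial_\alpha+C .$$
By hypothesis, the two maps $\Lambda_j:u|_{t=0}\mapsto-\partial_tu|_{t=0}$ differ by a bundle endomorphism $S_0$. Their symbols are determined by $\Lambda^2-\partial_t\Lambda+Q=0$, with principal symbol $|\xi|_h$.

Assign level $i$ to the boundary values of $\partial_t^ih^{\alpha\beta}$, $\partial_t^{i-1}B$ and $\partial_t^{i-2}C$. Suppose that all jets of level below $i\geq1$ agree. Let $h',B',C'$ be the differences at level $i$, with $C'=0$ if $i=1$. The symbol recursion shows that the symbols of order $1-i$ differ by
$$(2|\xi|)^{-i-1}\big(h'(\xi,\xi)I-2\sqrt{-1}\,|\xi|\,B'\cdot\xi-4|\xi|^2C'\big).$$
This equals $S_0$ if $i=1$, and $0$ otherwise.

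The odd part in $\xi$ gives $B'=0$. The determinant normalization makes $h'$ trace-free, so averaging over $|\xi|=1$ gives $S_0=0$ and $C'=0$. Then $h'=0$. By induction all jets agree.

We can therefore attach the same thin exterior collar to both manifolds, with the same operator on it and with trivial Dirichlet kernels. Call the extensions $\tilde\Sigma_j$. A solution on $\Sigma_1$ can be replaced by the solution on $\Sigma_2$ with the same Cauchy data. Hence solutions on $\tilde\Sigma_1,\tilde\Sigma_2$ with equal boundary values agree on the collar. The Dirichlet Green kernels also agree there.

**Matching.** Say that interior points $p\in\tilde\Sigma_1$ and $q\in\tilde\Sigma_2$ *match* if there is a linear isomorphism $J$ with $u_2(q)=Ju_1(p)$ for all these pairs of solutions. By Lemma 5.1, each point has at most one partner, and $J$ is unique.

Consider the open set of $p$ near which matching is given by a local diffeomorphism $\phi$ and a smooth $J$. Let $W$ be the union of its components that meet the collar.

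On $W$, identify the two bundles by $J$. The two operators annihilate the same 2-jets and have scalar principal symbols, so they differ by a positive scalar factor. In particular $\phi$ is conformal. Once this factor is accounted for, the Green kernels agree on $W\times W$. This follows by unique continuation from the collar, in one variable at a time.

Suppose that $W$ is not the whole interior. Then some coordinate ball in $W$ touches $\partial W$ at a point $p\in\Sigma_1$. Let $p_i\in W$ tend to $p$. The partners $\phi(p_i)$ stay in a compact subset of the interior of $\tilde\Sigma_2$. The maps $J_{p_i}^{\pm1}$ stay bounded, because solutions span every fibre. So every limit point is a partner of $p$. By uniqueness, $\phi(p_i)$ converges to the partner $q$ of $p$.

Choose $m$ pairs of solutions that form frames near $p$ and $q$, and write everything in these frames. Then $J=I$, and the operators have no term of order zero. By Lemma 5.1, choose matrix pairs with $\Xi_1^a=z_aI+O(|z|^2)$ at $p$, in some coordinates $z$. The functions $\operatorname{tr}\Xi_1^a$ are coordinates at $p$, and $\operatorname{tr}\Xi_2^a\circ\phi=\operatorname{tr}\Xi_1^a$ on $W$.

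The same construction starting from $q$ shows that $\phi$ extends smoothly to a neighbourhood of $p$. The last identity then shows that the $\operatorname{tr}\Xi_2^a$ are coordinates at $q$. Identify neighbourhoods of $p$ and $q$ by these two charts. This identification agrees with $\phi$ on $W$.

Make a common change of coordinates that flattens the touching sphere and gives $g_1(0)=I$. Recombine the $\Xi^a$ linearly to fit the new coordinates, and normalize $g_2^{11}=g_1^{11}$. The hypotheses of Proposition 4.1 now hold, with (3) supplied by Lemma 5.1. So the operators agree near $p$. By unique continuation, so do all pairs of solutions. Hence $p\in W$, a contradiction.

Thus $W$ is the whole interior, and by symmetry $\phi$ is a diffeomorphism. It is the identity on the collar, so it restricts to a diffeomorphism $\Sigma_1\to\Sigma_2$. The pair $(\phi,J)$ carries solutions to solutions and preserves boundary values. ∎

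By Lemma 5.1, the relation $u_2(y)=Ju_1(x)$ for all pairs characterizes $y=\phi(x)$ on the closed manifolds $\Sigma_j$ as well.

## 6. From Jacobi fields to the ambient metric

**Proposition 6.1.** *Let $\Sigma_j\subset M_j$ be admissible, with the same boundary. Suppose that collars of $\partial M$ near this boundary are identified so that:*

- *$g_1$ and $g_2$ are positively proportional at points of $\partial M$;*
- *$\Sigma_1(\gamma)$ and $\Sigma_2(\gamma)$ are tangent along $\gamma$, for all $\gamma$ near $\partial\Sigma_1$.*

*Then there is a diffeomorphism $\Psi$ between neighbourhoods of $\Sigma_1$ and $\Sigma_2$, equal to the identity on $\partial M$, such that $\Psi(\Sigma_1)=\Sigma_2$ and $\Psi^*g_2=cg_1$ for a constant $c>0$.*

*Proof.* **Step 1. Identifying the submanifolds.** Fix $\gamma$. Near it, write all the nearby submanifolds as graphs over a collar of $\Sigma_1(\gamma)$, with the fibres over $\gamma$ lying in $\partial M$. Corresponding graphs for the two metrics have equal Cauchy data. Differentiating with respect to the boundary values, so do corresponding Jacobi fields.

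The Jacobi operators have Laplace type for the induced metrics. Theorem 5 therefore gives a conformal diffeomorphism $\phi_\gamma:\Sigma_1(\gamma)\to\Sigma_2(\gamma)$ fixing $\gamma$. It also gives an isomorphism $J$ of normal bundles with $v_2=Jv_1$, whenever $v_1,v_2$ are the Jacobi fields of the same variation of $\gamma$.

Choose a smooth family $\gamma_f$ with $\gamma_0=\partial\Sigma_1$, where $f$ ranges over a small ball $\mathcal U\subset\mathbb R^d$. By Lemma 5.1 and compactness, we can arrange the following for both metrics: the Jacobi fields of this family realize every 2-jet allowed by the Jacobi equation, at every point of every $\Sigma_j(\gamma_f)$.

The maps $\phi_{\gamma_f}$ depend continuously on $f$, because limits of matching points match and partners are unique. They also depend smoothly on $f$. Indeed, locally $n-k$ Jacobi fields form a frame, and $k$ components of further Jacobi fields in that frame form a chart. These charts depend smoothly on $f$, and $\phi_{\gamma_f}$ is the identity in them.

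Choose a smooth family of parametrizations $F_1(f,\cdot):\Sigma\to\Sigma_1(\gamma_f)$, where $\Sigma=\Sigma_1$. Put $F_2(f,\cdot)=\phi_{\gamma_f}\circ F_1(f,\cdot)$. Both maps $F_j:\mathcal U\times\Sigma\to M_j$ are submersions. For a tangent vector $\xi=(\dot f,\dot x)$ at $(f,x)$, let $v_j^\xi$ be the Jacobi field generated by $\dot f$. Then
$$dF_j(\xi)^\perp=v_j^\xi(x),\qquad v_2^\xi=Jv_1^\xi.\tag{6.1}$$

**Step 2. The two submersions have the same fibres.** Let $\mathcal K=\ker dF_1$. For $\xi\in\mathcal K$, (6.1) shows that $X(\xi)=dF_2(\xi)$ is tangent to $\Sigma_2(\gamma_f)$. We prove that $X=0$.

Put $p(\xi)=\nabla^\perp v_2^\xi(x)$. This linear map sends $\mathcal K$ onto $\operatorname{Hom}(T,T^\perp)$, where $T$ is the tangent space of $\Sigma_2(\gamma_f)$. For sections $\xi,\zeta$ of $\mathcal K$, the formula for the variation of a tangent plane gives
$$(\nabla_\xi X(\zeta))^\perp=p(\xi)X(\zeta)+\mathrm{II}_2(X(\xi),X(\zeta)).$$
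The distribution $\mathcal K$ is involutive, so $\nabla_\xi X(\zeta)-\nabla_\zeta X(\xi)=X([\xi,\zeta])$ is tangent. Since $\mathrm{II}_2$ is symmetric,
$$p(\xi)X(\zeta)=p(\zeta)X(\xi).\tag{6.2}$$
In particular, $p(\xi)=0$ implies $X(\xi)=0$.

*Codimension at least two.* Take $p(\xi)=\alpha\otimes N$ and $p(\zeta)=\alpha'\otimes N'$, with $N,N'$ linearly independent. Then (6.2) gives $\alpha'(X(\xi))=0$ for every covector $\alpha'$. Such $\xi$ span $\mathcal K$, so $X=0$.

*Codimension one.* Choose a local unit normal, and regard $v=v_2$ as a function. For fixed $f$ and $\dot f$, choose the vector field $\dot x$ on $\Sigma$ so that $dF_1(\xi)$ is everywhere normal. Let $X_v$ be the tangential part of $dF_2(\xi)$. It is linear in $\dot f$, and it vanishes wherever the 1-jet of $v$ does. Hence
$$X_v=\beta\nabla v+vb$$
for a smooth endomorphism $\beta$ and a smooth vector field $b$. By (6.2), $\beta$ is symmetric. We must show that $\beta=0$.

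The metrics $h_j$ induced on $\Sigma$ by $F_j(f,\cdot)$ are conformal for every $f$. Their variations along $\xi$ are
$$-2\langle\mathrm{II}_1,v_1\rangle\qquad\text{and}\qquad-2\langle\mathrm{II}_2,v_2\rangle+\mathcal L_{X_v}h_2.$$
Therefore
$$\mathcal L_{X_v}h_2\text{ is a multiple of }h_2\text{ at each zero of }v.\tag{6.3}$$
At a given point, choose $v$ with zero 1-jet and with an arbitrary trace-free Hessian $Q$. Then (6.3) says that $\beta Q+Q\beta$ is scalar. Taking $Q$ off-diagonal in an eigenbasis of $\beta$ gives $\beta_i+\beta_j=0$ for $i\ne j$. If $k\ge3$, then $\beta=0$.

If $k=2$, then $\beta$ is trace-free. In an isothermal coordinate $z$, we then have $X_v^z=\beta^{zz}v_z+b^zv$. At a zero of $v$, the Jacobi equation gives $v_{z\bar z}=0$, and (6.3) becomes
$$(\partial_{\bar z}\beta^{zz})v_z+b^zv_{\bar z}=0 .$$
Since $v_z\in\mathbb C$ is arbitrary, $\beta^{zz}$ is holomorphic. On $\mathcal U\times\partial\Sigma$ we have $F_1=F_2$, and by transversality $\mathcal K$ is tangent to this boundary. So $\beta$ vanishes on $\partial\Sigma$, and hence everywhere.

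In all cases $\ker dF_1\subset\ker dF_2$. Equality follows by comparing dimensions.

**Step 3. The ambient map.** Near each point of $\{0\}\times\Sigma$, there is now a unique germ of diffeomorphism $\Psi$ with $F_2=\Psi\circ F_1$. Since $\Sigma_1$ is compact and embedded, these germs define one map near $\Sigma_1$. It is injective on $\Sigma_1$, so it is a diffeomorphism on a smaller connected neighbourhood. It is the identity on $\partial M$.

The 1-jets of our Jacobi fields are arbitrary. So at each interior point near $\Sigma_1$, the tangent planes of the $\Sigma_1(\gamma_f)$ fill a nonempty open set of $k$-planes. On each of these planes, $g'=\Psi^*g_2$ is a positive multiple of $g_1$.

Fix independent vectors $e,e'$ in one such plane. Every vector near $e$ lies, together with $e'$, in another such plane. Thus the ratio $g'(w,w)/g_1(w,w)$ is constant for $w$ near $e$. It follows that $g'=cg_1$ for a positive function $c$.

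Each $\Sigma_1(\gamma_f)$ is minimal for both $g_1$ and $cg_1$. By the conformal transformation law for mean curvature, $\nabla c$ is tangent to it. Since $k<n$, a vector contained in an open set of $k$-planes is zero. So $c$ is constant. ∎

**Proof of Theorem 1.** Identify collars by boundary normal coordinates, so that $g_1=g_2$ at points of $\partial M$. Let $\eta_j$ be the outward unit conormal of $\Sigma_j(\gamma)$. For $V$ tangent to $\partial M$, the first variation formula reads
$$d\mathcal A_{\Sigma_j}(V)=\int_\gamma g_j(\eta_j,V).$$
So $\eta_1$ and $\eta_2$ have the same component tangent to $\partial M$. Both are outward unit vectors, so they are equal. Proposition 6.1 applies, and $c=1$ because the boundary metrics agree. ∎

**Proof of Corollary 4.** Corresponding graphs are tangent along their boundaries, so Proposition 6.1 applies. The map $\Psi$ is conformal for the Euclidean metric, so by Liouville's theorem it is a Möbius transformation. It fixes an open piece of a hypersurface and preserves its sides. Hence it is the identity. ∎

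## 7. Global results

**Proof of Corollary 2.** Let $\Psi_t$ be the isometry near $\Sigma_1^t$ given by Theorem 1. For $s$ near $t$, it maps $\Sigma_1^s$ onto $\Sigma_2^s$, by local uniqueness of the minimal submanifold with a given boundary. The isometries $\Psi_t$ and $\Psi_s$ have the same 1-jet along $\partial\Sigma_1^s$, so they agree near the connected set $\Sigma_1^s$. The map equal to $\Psi_t$ on each $\Sigma_1^t$ is therefore a local isometry. It is bijective because it is bijective leaf by leaf. ∎

**Proof of Theorem 3.** The normal speed of the foliation is a positive Jacobi field, so the leaves are admissible.

We first check that $\mathcal A_{\Sigma^t}(\gamma)$ is the least area for $\gamma$ near $\partial\Sigma^t$. Using a cutoff in $s$, perturb the boundaries $\partial\Sigma^s$ for $s$ near $t$, so that $\partial\Sigma^t$ becomes $\gamma$. The corresponding minimal discs form a family that is $C^1$-close to the original one, so they still foliate. The unit normal field of this foliation is divergence-free, and it calibrates $\Sigma^t(\gamma)$.

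In case (a) the same holds for $g_2$. Corollary 2 then gives an isometry away from the two exceptional points.

In case (b) we use the regularity and compactness theory for minimizing hypersurfaces [Al, HS, Si]. For $n\le7$ and strictly mean convex boundary, every minimizer spanning a smooth connected $\gamma\subset\partial M$ is a smooth connected properly embedded hypersurface, transverse to $\partial M$. If the boundaries converge smoothly, then minimizers subconverge smoothly to a minimizer.

Let $\Sigma'$ be a $g_2$-minimizer for $\partial\Sigma^t$. Any small deformation of $\Sigma'$ with boundary $\gamma$ has area at least $\mathcal A_{\Sigma^t}(\gamma)$, with equality at $\Sigma'$. This has two consequences.

- The first variations agree, which determines the conormal of $\Sigma'$. By unique continuation, $\Sigma'$ is the only minimizer.
- For a fixed variation of the boundary, the second variation of area is bounded below. Suppose that $w\ne0$ is a Jacobi field vanishing on $\partial\Sigma'$. Adding $aw$ to the normal velocity $v$ changes the second variation by $2a\int_{\partial\Sigma'}v\,\partial_\eta w$. For suitable $v$ this is unbounded below in $a$, a contradiction. So $\Sigma'$ is admissible.

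By compactness and uniqueness, the minimizer for each nearby $\gamma$ is $\Sigma'(\gamma)$. Hence $\mathcal A_{\Sigma'}=\mathcal A_{\Sigma^t}$. As in the proof of Corollary 2, the isometries from Theorem 1 combine into a local isometry $\Psi$, defined away from the two points.

This map fixes the boundary and sends the interior to the interior. It is Lipschitz, so it extends continuously to $M$. Its restriction to the open ball is therefore a proper local diffeomorphism. It is thus a covering of the open ball, and hence bijective.

In both cases, the isometry of the interiors extends to an isometry of the metric completions that fixes $\partial M$. In boundary normal coordinates it is the identity, so it is smooth up to the boundary. ∎

## References

[ABN] S. Alexakis, T. Balehowsky, A. Nachman, *Determining a Riemannian metric from minimal areas*, Adv. Math. 366 (2020), 107025.

[AGTU] P. Albin, C. Guillarmou, L. Tzou, G. Uhlmann, *Inverse boundary problems for systems in two dimensions*, arXiv:1105.4565.

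[Al] W. Allard, *On the first variation of a varifold: boundary behavior*, Ann. of Math. 101 (1975).

[ALLS] S. Alvarez, T. Lefeuvre, B. Lowe, G. Smith, *Foliated Plateau problems, surface Radon transforms, and boundary area rigidity in dimension three*, arXiv:2609.29470.

[BCFK] N. Bao, C. Cao, S. Fischetti, C. Keeler, *Towards bulk metric reconstruction from extremal area variations*, arXiv:1904.04834.

[BLST] L. Busch, T. Liimatainen, M. Salo, L. Tzou, *Generalized boundary rigidity and minimal surface transform*, arXiv:2510.23366.

[Ch] C.-K. K. Chien, *On evolution of mean curvature and minimal areas in general codimension for inverse problems*, arXiv:2611.11837.

[CJLT] L. Chen, Y. Jiang, H. Liu, L. Tao, *Determining Schrödinger potentials on Riemannian manifolds*, arXiv:2609.18711.

[CLLT] C. Cârstea, M. Lassas, T. Liimatainen, L. Tzou, *Recovering a Riemannian manifold from minimal surface areas*, arXiv:2610.13405.

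[CLT] C. Cârstea, T. Liimatainen, L. Tzou, *The Calderón problem on Riemannian surfaces and of minimal surfaces*, arXiv:2406.16944.

[GSUZ] H. Grebnev, P. Stefanov, G. Uhlmann, H. Zhou, *The linearized minimal surfaces problem*, arXiv:2606.24682.

[H] L. Hörmander, *Linear Partial Differential Operators*, Springer, 1963.

[HS] R. Hardt, L. Simon, *Boundary regularity and embedded solutions for the oriented Plateau problem*, Ann. of Math. 110 (1979).

[LLS] M. Lassas, T. Liimatainen, M. Salo, *The Poisson embedding approach to the Calderón problem*, Math. Ann. 377 (2020).

[LU] J. Lee, G. Uhlmann, *Determining anisotropic real-analytic conductivities by boundary measurements*, Comm. Pure Appl. Math. 42 (1989).

[N] J. Nurminen, *An inverse problem for the minimal surface equation*, arXiv:2203.09272.

[O1] Open AI, *Smooth anisotropic uniqueness in the Calderón problem from one boundary patch*, preprint, September 2026, github.com/openai/math.

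[O2] OpenAI, *Determination of a metric and a unitary connection from one boundary patch*, preprint, October 2026, github.com/openai/math.

[PSU] G. Paternain, M. Salo, G. Uhlmann, *Invariant distributions, Beurling transforms and tensor tomography in higher dimensions*, Math. Ann. 363 (2015).

[Si] L. Simon, *Lectures on Geometric Measure Theory*, Australian National University, 1983.
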